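\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{ipotesi}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand\R{{\mathbb R}}
\newcommand\eps{\varepsilon}
\newcommand\ph{\varphi}
\newcommand\supp{{\rm spt}}
\newcommand\sing{{\rm Sing_b}}
\newcommand\dist{{\rm dist}}
\newcommand\dv{{\rm div}\,}
\newcommand\Lip{{\rm Lip}}
\newcommand\B{{\mathbf B}}
\newcommand\bH{{\mathbf H}}
\newcommand\bG{{\mathbf G}}
\newcommand\bV{{\mathbf V}}
\newcommand\bW{{\mathbf W}}
\newcommand\bI{{\mathbf I}}
\newcommand\bD{{\mathbf D}}
\newcommand\bd{{\mathbf d}}
\newcommand\cA{{\mathcal A}}
\newcommand\cH{{\mathcal H}}
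\newcommand\cN{{\mathcal N}}
\newcommand\cP{{\mathcal P}}
\newcommand\cU{{\mathcal U}}
\newcommand\cX{{\mathcal X}}
\newcommand\fe{{\mathfrak e}}
\def\a#1{\left\llbracket{#1}\right\rrbracket}

\title[Boundary regularity of area minimizing currents]{Boundary regularity of area minimizing currents:\\ rectifiability and the Gevrey threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{49Q15, 49N60, 49Q05}
\keywords{Area minimizing currents, Boundary regularity, Rectifiability, Unique continuation}

\begin{document}
\begin{abstract}
We prove that the boundary singular set of an $m$-dimensional area minimizing integral current in Euclidean space is countably $(m-2)$-rectifiable whenever the boundary is an integer multiple of a submanifold of Gevrey class $2$. Dimension, codimension and multiplicity are arbitrary. The exponent is optimal: in every larger Gevrey class the singular set can have dimension greater than $m-2$. For $C^\infty$ boundaries we show that infinite order contact with a smooth submanifold is the only obstruction.
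\end{abstract}
\maketitle

\section{Introduction}
The aim of this paper is to carry the partial regularity theory of area minimizing currents up to the boundary, and to find how smooth the boundary must be for this to be possible. The answer is Theorem~\ref{t:main}.

\begin{ipotesi}\label{i:main}
Let $m\geq2$ and $n,q\geq1$ be integers and let $U\subset\R^{m+n}$ be an open ball. We are given
\begin{itemize}
\item[(B)] an oriented, properly embedded $C^\infty$ submanifold $\Gamma\subset U$ of dimension $m-1$;
\item[(C)] an $m$-dimensional integral current $T$, area minimizing in $U$, with $\partial T=q\a\Gamma$ in $U$.
\end{itemize}
\end{ipotesi}

The density $\Theta(T,p)$ exists at every $p\in\Gamma$ and is at least $q/2$.

\begin{definition}
A point $p\in\Gamma$ is \emph{one-sided} if $\Theta(T,p)=q/2$ and \emph{two-sided} otherwise. A two-sided point is \emph{regular} if near it $\supp(T)$ lies in a smooth $m$-dimensional submanifold. A one-sided point is \emph{regular} if near it $T$ is a sum of positive multiples of smooth submanifolds with boundary $\Gamma$ which meet only along $\Gamma$. The remaining points of $\Gamma$ form $\sing(T)$.
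\end{definition}

We say that $\Gamma$ is of \emph{Gevrey class $s$} if it is locally the graph of a map $g$ with $|D^kg|\leq C^{k+1}(k!)^s$ for all $k$. A set is \emph{countably $k$-rectifiable} if countably many Lipschitz images of $\R^k$ cover $\cH^k$-almost all of it.

\begin{theorem}\label{t:main}
{\rm (a)} If $T$ is as in Assumption~\ref{i:main} and $\Gamma$ is of Gevrey class $2$, then $\sing(T)$ is countably $(m-2)$-rectifiable.

{\rm (b)} For every $s>2$ and $m,n\geq2$ there is $T$ as in Assumption~\ref{i:main}, with $q=1$ and $\Gamma$ of Gevrey class $s$, such that $\dim_H\sing(T)>m-2$.
\end{theorem}

The interior singular set has dimension at most $m-2$ by Almgren's theorem \cite{Alm}, proved anew by De Lellis and Spadaro \cite{DS1,DS3,DS4,DS5}. Its rectifiability is due to De Lellis, Minter and Skorobogatova \cite{DSk,DMS} and to Krummel and Wickramasekera \cite{KW}. In case (a) the whole singular set of $T$ is therefore countably $(m-2)$-rectifiable.

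At the boundary, Hardt and Simon \cite{HS} proved full regularity for $n=q=1$. One-sided points are also understood. They are regular if $q=1$ (Allard \cite{All}) or $m=2$ (De Lellis, Nardulli and Steinbr\"uchel \cite{DNS}), and in general the singular ones form an $(m-3)$-rectifiable set (Fleschler and Resende \cite{FR}). Once two-sided points are allowed, the general result in the literature is that the regular points are dense in $\Gamma$. It is due to De Lellis, De Philippis, Hirsch and Massaccesi \cite{DDHM} for $q=1$ and to \cite{FR} for all $q$. An example in \cite{DDHM} has $\Gamma\in C^\infty$ and $\dim_H\sing(T)=m-1$. For real analytic data and $m=2$, De Lellis and Zhao \cite{DZ} showed that the linearized problem has isolated singularities, as suggested by a conjecture of White \cite{Wh}.

This paper deals with two-sided points. Such a point $p$ is \emph{of infinite order} if near $p$ there is a smooth $m$-dimensional submanifold $M\supset\Gamma$ such that the mean curvature of $M$, and the restriction of $\dist(\cdot,M)$ to $\supp(T)$, are $O(|z-p|^k)$ for every $k$. Together with the results just quoted on one-sided points, the next two theorems give Theorem~\ref{t:main}(a). Part (b) is proved in the appendix.

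\begin{theorem}\label{t:smooth}
Under Assumption~\ref{i:main}, the two-sided points which are not of infinite order form a countably $(m-2)$-rectifiable set.
\end{theorem}

\begin{theorem}\label{t:uc}
If $\Gamma$ is of Gevrey class $2$, every point of infinite order is regular.
\end{theorem}

Note that the Gevrey class $2$ contains cut-off functions, so $\Gamma$ itself has no unique continuation property. As in \cite{DS5}, we measure the order of contact of $T$ with a smooth surface and then blow up, but we use no center manifold. The argument has four steps.

\subsection{Approximation}
In Section~\ref{s:appr} we approximate $T$, with a superlinear error, by a multiple valued graph over any almost minimal surface containing $\Gamma$. The model is \cite{DS3}.

\subsection{Finite order of contact}
In Section~\ref{s:freq} we attach an almost monotone frequency function to every point of finite order. Where the height has no power decay we modify the planar frequency of \cite{KW} by a power of the density excess, so that it stays monotone through the non-flat scales. In Section~\ref{s:rect} we deduce Theorem~\ref{t:smooth} from the Reifenberg theorems of Naber and Valtorta \cite{NV}, as was done for Dir-minimizers in \cite{DMSV}. The normalization by odd harmonic functions comes from \cite{DZ}.

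\subsection{Exponential contact}
In Section~\ref{s:gevrey} we estimate the Taylor series at a point of infinite order, one degree at a time. Each step loses a factor close to $2$ and gains a factor $e$. It follows that at scale $r$ the current is $e^{-c/r}$-close to a minimal graph.

\subsection{Collapse of the sheets}
The rate $e^{-c/r}$ is critical for uniqueness in a half-space, as in the Watson--Nevanlinna theorem for holomorphic functions (see \cite{Sok}). In Section~\ref{s:carl} we prove an analogue for currents. Comparison with minimal graphs appears in \cite{BD,BDF,OAI}, and Carleman estimates for multiple valued maps in \cite{HaS}.

\section{Approximation over a reference graph}\label{s:appr}
We use the following standard facts (see \cite{All}, \cite[Chapter 3]{DDHM}, \cite{FR}). The first variation of $T$ vanishes on fields tangent to $\Gamma$. At scales where $\Gamma$ is almost flat, $\|T\|(\B_r(z))\geq cr^m$ for $z\in\supp(T)$. The rescalings of $T$ at $p\in\Gamma$ subconverge, as currents and as varifolds, to minimizing cones with boundary $q\a{T_p\Gamma}$. Such a cone, if invariant along $T_p\Gamma$, is a sum of half-planes, and two of them with opposite boundaries must form a plane. At a two-sided point it is therefore \emph{flat}, that is,
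\begin{equation}\label{e:flat}
(Q+q)\a{\pi^+}+Q\a{\pi^-},\qquad Q\geq1,
\end{equation}
where $\pi^\pm$ are the halves of a plane $\pi\supset T_p\Gamma$. Constants depending only on $m,n,q,Q$ are called geometric. For multiple valued maps we follow \cite{DS1}.

\subsection{References}
Take orthonormal coordinates $z=(z',z_m,z'')\in\R^{m-1}\times\R\times\R^n$ in which $\Gamma=\{(z',\zeta(z'),g(z'))\}$. They are \emph{adapted at $p$} if $p=0$ and $D\zeta(0)=0$, $Dg(0)=0$. Set
\[
x=(x',x_m):=(z',z_m-\zeta(z')),\qquad \bar x:=(x',-x_m),\qquad \Pi:=\{x_m=0\}.
\]
A \emph{reference} is a smooth $\R^n$-valued map $\ph(x)$ with $\ph(x',0)=g(x')$. Its \emph{displacement} is $Y_\ph(z):=z''-\ph(x)$. The area of $\{Y_\ph=0\}$ is $\int\cA(D\zeta,D\ph)\,dx$, where $\cA(\cdot,P)$ is real analytic in all variables and $\partial_P\cA-P$ vanishes to second order at the origin. We put
\[
F=F_\ph:=-\dv\partial_P\cA(D\zeta,D\ph),\qquad a(x):=\partial_P^2\cA(D\zeta,D\ph).
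\]

\begin{ipotesi}\label{i:cyl}
$B_1\subset\R^m$ is a unit ball with any center. The image $S$ under $z\mapsto(x,y)=(x,Y_\ph(z))$ of the restriction of $T$ to an open set satisfies, over $B_1$: $\supp(S)\subset\{|y|\leq1\}$, $\partial S=q\a{\Pi\times\{0\}}$, and $S$ projects to $\R^m$ with multiplicity $\theta=Q+q$ on $\{x_m>0\}$ and $\theta=Q$ on $\{x_m<0\}$. Moreover, over $B_1$,
\[
|D\zeta|+|D^2\zeta|+|D\ph|+|D^2\ph|\leq\eta,\qquad \int|y|^2\,d\|S\|+\sup|F|^2\leq d^2 .
\]
We also allow the \emph{interior case}: $\zeta=0$, $\ph$ is unconstrained, $\partial S=0$, and $\theta$ is constantly $Q$ or $Q+q$. Conditions involving $\Pi$ are then void.
\end{ipotesi}

The excess measure is $\mu(E)=\mu_S(E):=\|S\|(E\times\R^n)-\int_E\theta$. A map $f$ with $\theta(x)$ values is \emph{admissible} if its traces on $\Pi$ satisfy $f^+=f^-+q\a0$. Then $\sum_if_i$ and $|f|^2$ have no jump across $\Pi$.

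\begin{theorem}[Approximation]\label{t:appr}
There are geometric constants $\gamma,c_0\in\,]0,1[$ and $C$ such that the following holds under Assumption~\ref{i:cyl}, if $\eta$ and $d$ are small.
\begin{itemize}
\item[(i)] $\mu(B_{1-\sigma})\leq C\sigma^{-2}d^2$ for $0<\sigma<1$, and $|y|\leq Cd^\gamma$ on $\supp(S)$ over $B_{1/2}$.
\item[(ii)] There is an admissible $f$ on $B_{c_0}$, with $\sup|f|+\Lip(f)\leq Cd^\gamma$, whose graph coincides with $S$ over a set $K$ such that $\|S\|((B_{c_0}\setminus K)\times\R^n)\leq Cd^{2+\gamma}$.
\item[(iii)] If along a sequence $\eta_j+d_j+d_j^{-1}\sup|F_j|\to0$, then $f_j/d_j$ subconverges in $L^2(B_{c_0})$ to an admissible map which is locally Dir-minimizing among admissible maps.
\end{itemize}
\end{theorem}

\begin{proof}
\emph{Step 1.} Let $S-S'$ be a cycle, compactly supported over a closed ball $B\subset B_1$ of radius $\rho$. We claim that for small $\vartheta>0$
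\begin{equation}\label{e:qm}
\mu_S(B)\leq\big(1+C(\eta+d+\vartheta)\big)\mu_{S'}(B)+C\vartheta^{-1}\rho^{m+2}\sup|F|^2 .
\end{equation}
In the variables $(x,y)$ the area integrand is a norm $\Psi(x,\xi)$ on $m$-vectors, $O(\eta)$-close to $|\xi|$ in $C^2$ near the unit sphere. Let $\xi_0=e_1\wedge\dots\wedge e_m$. Split the form $D_\xi\Psi(x,\xi_0)$ as $\Omega_0+\Omega_1+\Omega_2$, where the summands contain no, one, and at least two factors $dy$. For unit simple $\xi$,
\[
\Psi(x,\xi)-\langle\Omega_0+\Omega_1,\xi\rangle=(1+O(\eta))(1-\xi\cdot\xi_0),
\]
and $1-\xi\cdot\xi_0$ integrates to the excess. The form $\Omega_0$ is closed and $d\Omega_1=\pm F\cdot dy\wedge dx$. Integrating $F$ in $x_1$, we replace $\Omega_1$ over $B$ by a form of the same type, with the same differential and of size $C\rho\sup|F|$. Its action on $S$ over $B$ is at most $C\rho\sup|F|\,(\mu_S(B)+(\rho^m\mu_S(B))^{1/2})$, and likewise for $S'$. The minimality of $T$ gives \eqref{e:qm}.

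\emph{Step 2.} Push $S$ forward by $(x,y)\mapsto(x,\chi(x)y)$, where $\chi=0$ on $B_s$ and $\chi=1$ near the complement of $B_{s'}$. The $\xi_0$-component of $\xi$ does not change. Since $y\otimes\nabla\chi$ has rank one, the other components are at most $C(|\xi-\xi_0|+|y||\nabla\chi|)$. So \eqref{e:qm} gives
$\mu(B_s)\leq C\mu(B_{s'}\setminus B_s)+C(s'-s)^{-2}d^2$.
Filling the hole and iterating yields the first bound in (i). The second follows from the lower density bound.

\emph{Step 3.} Call a ball \emph{good} if it is centered on $\Pi$ or misses $\Pi$. We treat the first kind, the second being simpler. Let $\boldsymbol\xi$ and $\boldsymbol\rho$ be Almgren's bi-Lipschitz embedding of multiple points in a Euclidean space and the Lipschitz retraction onto its image \cite[Theorem 2.1]{DS1}. Put $\jmath(b):=\boldsymbol\xi(\boldsymbol\xi^{-1}\boldsymbol\rho(b)+q\a0)$. We encode an admissible $f$ by $V=(b,w)$, where
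\[
b(x):=\boldsymbol\xi(f(\bar x)),\qquad w(x):=\boldsymbol\xi(f(x))-\jmath(b(x))\qquad(x_m>0),
\]
$b$ is extended evenly and $w$ oddly. Conversely, any $V$ with these symmetries gives an admissible map, equal to $\boldsymbol\xi^{-1}\boldsymbol\rho(b)$ below $\Pi$ and to $\boldsymbol\xi^{-1}\boldsymbol\rho(w+\jmath(b))$ above. Decoding is a left inverse of encoding, and both operations increase Lipschitz constants and $L^p$ norms of gradients by bounded factors.

Let $B_{4\rho}$ be good and $\mu(B_{4\rho})\leq c\lambda^2\rho^m$ with $\lambda$ small. Let $K$ consist of the $x\in B_{3\rho}$ such that $\mu(B')\leq\lambda^2|B'|$ for every ball $B'\subset B_{4\rho}$ containing $x$ or $\bar x$. The cycle $S+q\a{\{x_m<0\}\times\{0\}}$ has excess at most $\mu$. By the first Lipschitz approximation \cite[Proposition 3.2]{DS3}, which needs no minimality, over $K$ it is a multiple valued graph with Lipschitz constant $C\lambda$. Over a.e.\ point of $K$ the slice of $S$ has no negative atom, since such an atom gives excess density at least $2$. So we may remove $q\a0$ below $\Pi$, and this preserves $1$-Wasserstein distances. Thus $S$ is a graph over $K$, and its code satisfies $|w|\leq C\lambda|x_m|$ and is $C\lambda$-Lipschitz on $K$. Extending, symmetrizing and decoding gives an admissible $f$ on $B_{3\rho}$ with $\Lip(f)\leq C\lambda$ whose graph equals $S$ over $K$. Let $\fe$ be the density of $\mu$, set equal to $\infty$ on the singular part. The maximal inequality gives
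\begin{equation}\label{e:weak}
|B_{3\rho}\setminus K|\leq C\lambda^{-2}\mu(B_{4\rho}\cap\{\fe>\lambda^2/2\}).
\end{equation}

\emph{Step 4.} For every $\vartheta>0$, if $\rho^{-m}\mu(B_{24\rho})$ is small enough, then
\begin{equation}\label{e:rh}
\mu(\bar B_\rho)\leq C\vartheta\mu(B_{24\rho})+C_\vartheta\rho^{-m}\Big(\int_{B_{24\rho}}\sqrt\fe\,dx\Big)^2+Cd^2\rho^m .
\end{equation}
It suffices to prove this for a good ball $B_{4\rho}$ in place of $B_{24\rho}$. Let $E:=\rho^{-m}\mu(B_{4\rho})$ and use Step 3 with $\lambda=E^{1/4m}$. Then
\[
\int|DV|^2\leq CE\rho^m,\qquad\int|DV|\leq C\int\sqrt\fe+CE^{1-1/4m}\rho^m .
\]
Choose $s\in\,]\rho,2\rho[$ so that the energy of $V$ within distance $2\vartheta\rho$ of $\partial B_s$ is at most $C\vartheta E\rho^m$, and the slice over $\partial B_s$ of $S$ minus the graph of $f$ has mass at most $CE^{1-1/2m}\rho^{m-1}$. By the isoperimetric inequality this slice bounds a current over $\bar B_s$ of mass $CE^{(2m-1)/(2m-2)}\rho^m=o(E)\rho^m$. Replace $V$ in $B_{s-\vartheta\rho}$ by its mollification at scale $\vartheta\rho$, and interpolate linearly to $V$ on $\partial B_s$. The new map is $C\lambda$-Lipschitz and its energy in $B_s$ is at most $C\vartheta E\rho^m+C_\vartheta\rho^{-m}(\int|DV|)^2$. Its decoded graph and the isoperimetric filling form a competitor, and \eqref{e:qm} gives \eqref{e:rh}.

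\emph{Step 5.} Let $d\leq t\leq d^{1/2}$ and $s\leq1/2$. Around $\mu$-a.e.\ point of $B_s\cap\{\fe>t\}$ take the largest ball in $B_{3/4}$ with $\mu(\bar B_\rho)\geq t|B_\rho|$. Then $\rho\leq Cd^{1/m}$ and $\mu(B_{120\rho})\leq Ct\rho^m$. For a small fixed $\vartheta$, \eqref{e:rh} gives $\int_{B_{24\rho}}\sqrt\fe\geq c\sqrt t\rho^m$. The sets $\{\fe\leq t/L\}$ and $\{\fe>Lt\}$ contribute at most $C\sqrt{t/L}\,\rho^m$ to this integral. For a large geometric $L$, Vitali's lemma therefore yields
\[
\mu(B_s\cap\{\fe>Lt\})\leq C\mu(B_{s'}\cap\{t/L<\fe\leq Lt\}),\qquad s':=s+Cd^{1/m}.
\]
Hence the left side is at most $\frac C{C+1}\mu(B_{s'}\cap\{\fe>t/L\})$. Iterating $c|\log d|$ times, we get $\mu(B_{1/3}\cap\{\fe>d^{1/2}\})\leq Cd^{2+4\gamma}$ for a small geometric $\gamma$. Now (ii) follows from Step 3 and \eqref{e:weak}, with $\lambda=d^\gamma$, in a good ball of fixed size.

\emph{Step 6.} In (iii), the codes $V_j/d_j$ are bounded in $W^{1,2}$, so a subsequence has an admissible limit $u$. Let $u'$ be admissible and equal to $u$ outside $B_s$, $s<c_0$, and let $\vartheta>0$. Passing to a subsequence, choose a shell outside $B_s$ in which all $V_j/d_j$ have energy at most $\vartheta$. Take a symmetric Lipschitz truncation $V'$ of the code of $u'$, and interpolate in the shell between $d_jV'$ and $V_j$. If the truncation is fine enough, the decoded maps have Lipschitz constant $o(1)$, energy at most $C\vartheta d_j^2$ in the shell, and energy at most $({\rm Dir}(u')+\vartheta)d_j^2$ in the ball it encloses. We join their graphs to $S_j$ outside the shell as in Step 4, at cost $o(d_j^2)$ by (ii). Then \eqref{e:qm} and lower semicontinuity give ${\rm Dir}(u,B_s)\leq{\rm Dir}(u',B_s)+C\vartheta$.
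\end{proof}

\subsection{First variations}
On $S$ we write $u:=y$. We let $Du$ be the slope of the tangent plane where this is a positively oriented graph of slope at most $1$, and $Du:=0$ elsewhere. By Theorem~\ref{t:appr}, a quadratic expression in $(u,Du)$ has the same integral against $\|S\|$ as the corresponding expression in $(f,Df)$ against $dx$, up to $Cd^{2+\gamma}$.

\begin{corollary}\label{c:var}
Let $\sigma\leq\frac12$ and $d\leq\sigma^C$. Let $\chi$, $X$, $Z$ be scalar, $\R^m$-valued and $\R^n$-valued functions of $x$, supported in $B_{1-\sigma}$, with $C^1$ norm at most $1$. Integrating against $\|S\|$, we have up to errors $\sigma^{-C}d^{2+\gamma}$
\begin{gather}
\int a[Du,\chi Du+u\otimes\nabla\chi]+\chi F\cdot u\approx0,\label{e:out}\\
\int a[Du,Du\,DX]-\tfrac12(a\,\dv X+\partial_Xa)[Du,Du]+F\cdot Du\,X\approx0\quad\text{if $X_m|_\Pi=0$},\label{e:in}\\
\int|u|^2\dv X+2u\cdot Du\,X\approx0,\label{e:parts}
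\end{gather}
and up to errors $\sigma^{-C}d^2$
\begin{equation}\label{e:lin}
\int u\,\dv X+Du\,X\approx0,\qquad\int a[Du,DZ]+F\cdot Z\approx0\quad\text{if $Z|_\Pi=0$}.
\end{equation}
\end{corollary}

\begin{proof}
A partition of unity at scale $\sigma$ and a rescaling reduce us to test functions supported in $B_{c_0}$. The field $(X,\chi y+Z)$ is tangent to $\Pi\times\{0\}$. So the first variation of $\int\Psi$ along it vanishes on $S$, and is $O(d^{2+\gamma})$ on the graph of $f$. Up to a constant and a boundary term, the $\Psi$-area of that graph is $\int\sum_i\frac12a[Df_i,Df_i]+F\cdot f_i+O(|Df_i|^3)$. Differentiating gives \eqref{e:out}, \eqref{e:in} and the second part of \eqref{e:lin}. The other two identities are exact for $f$.
\end{proof}

\section{Frequency function and order of contact}\label{s:freq}
Fix a two-sided point $p=0$. Constants in this section may depend on $p$. Set
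\[
\psi_r:=(1-|z|^2/r^2)_+^3,\quad\omega_r:=\tfrac18(1-|z|^2/r^2)_+^4,\quad\langle v,w\rangle_r:=r^{-m-2}\int\psi_r\,v\cdot w\,d\|T\|,
\]
with norm $\|\cdot\|_r$. Note that $\nabla\omega_r=-r^{-2}\psi_rz$. A dot denotes $r\frac d{dr}$. We write $v^T$ and $v^\perp$ for the parts of $v$ tangent and normal to $T$, and $\nabla Y[v]:=DY\,v^T$. Let $\cP_J$ be the space of $\R^n$-valued harmonic polynomials in $x$ of degree at most $J$ which are odd in $x_m$.

\begin{definition}[Order of contact]
A reference $\ph$, in coordinates adapted at $p$, is \emph{formally minimal} if $D\ph(0)=0$ and $F_\ph$ vanishes to infinite order at $0$. Its \emph{order} is $\liminf_{r\to0}\log\|Y_\ph\|_r/\log r$. We let $\alpha=\alpha(p)\in[0,\infty]$ be the supremum of these orders.
\end{definition}

The Cauchy--Kovalevskaya recursion and Borel's lemma produce formally minimal references tangent to any plane $\pi\supset T_p\Gamma$. They also allow us to change a given one by $h+O(|x|^{i+1})$, for any $h\in\cP_i$ homogeneous of degree $i\geq2$.

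If $\alpha>0$, the tangent cone is unique and of the form \eqref{e:flat}. If two references have different positive orders, the smaller order is that of their difference, hence an integer. So a finite $\alpha$ is attained. If $\alpha=\infty$, the Taylor series of a maximizing sequence stabilize, and by Borel's lemma and the lower density bound $p$ is of infinite order. From now on $\alpha<\infty$.

\begin{definition}[Frequency functions]
If $\alpha>0$, take $\ph$ of order $\alpha$ and set $Y:=Y_\ph$,
\begin{gather*}
\bH:=\|Y\|_r^2,\qquad\bG:=\langle Y,\nabla Y[z]-Y\rangle_r,\qquad\bV:=\|\nabla Y[z]-Y\|_r^2,\\
2\bW:=r^{-m}\int\omega_r|\nabla Y|^2\,d\|T\|-\bH .
\end{gather*}
If $\alpha=0$, let $Y=Y_r$ be the orthogonal projection onto $\pi_r^\perp$, where the $m$-plane $\pi_r\supset T_p\Gamma$ minimizes $\|Y\|_r$. With $\Theta_r:=r^{-m}\int\omega_r\,d\|T\|$ set
\begin{gather*}
\bH:=\|Y\|_r^2+\sqrt r,\qquad\bG:=-\langle Y,z^\perp\rangle_r+\tfrac14\sqrt r,\qquad\bV:=\|z^\perp\|_r^2+\tfrac1{16}\sqrt r,\\
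\bW:=\Theta_r-\Theta_{0^+}+\tfrac18\sqrt r .
\end{gather*}
In both cases $\bI:=2\bW/\bH$ and $\bD:=\bV/\bH-\bG^2/\bH^2\geq0$.
\end{definition}

With $\lambda=\bG/\bH$, expanding the square gives
\begin{equation}\label{e:drop}
\|\nabla Y[z]-(1+\lambda)Y\|_r^2=\bD\bH\quad(\alpha>0),\qquad\|z^\perp+\lambda Y\|_r^2\leq\bD\bH\quad(\alpha=0).
\end{equation}
When $T$ is close to a plane it projects onto it with positive multiplicity. So two planes from which $T$ has small height $d$ are $Cd$-close. In particular, if $\alpha=0$ then $\liminf\log\bH/\log r=0$, for otherwise $\pi_r$ would converge at a power rate.

\begin{theorem}[Main frequency estimate]\label{t:freq}
There is $A$ such that for small $r$
\begin{equation}\label{e:doub}
\bH(4r)\leq4^A\bH(r),\qquad\bH(r)\geq r^A .
\end{equation}
Moreover $\int_0(\bD+\bV)\frac{dr}r<\infty$, and $\bG/\bH\to\alpha$, $\dot\bH/\bH\to2\alpha$ as $r\to0$.
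\end{theorem}

\begin{lemma}\label{l:id}
Let $\bar\bH:=\bH(4r)$. If $\alpha=0$, then
\[
\dot\bW=\bV+O(r),\qquad2\bW=\bG+O(\bar\bH^{1+\gamma}),\qquad\dot\bH=2\bG+O(\min\{\bar\bH^{1+\gamma},\bV(4r)\}).
\]
If $\alpha>0$, the three identities hold with errors $O(r^\gamma\bar\bH)+O(r^\infty)$, for a smaller $\gamma=\gamma(\alpha)>0$, and $\bV\leq C\bar\bH+O(r^\infty)$. In both cases $|\bG|+|\bW|\leq C\bar\bH+O(r^\infty)$.
\end{lemma}

\begin{proof}
Let $\alpha>0$. At scale $2r$, Assumption~\ref{i:cyl} holds with $\eta=O(r)$ and $d^2=C\bar\bH+O(r^\infty)\leq r^\alpha$. Within the stated errors we may replace $\|T\|$, $|z|$, $\nabla Y[z]$ and $a$ by $\|S\|$, $|x|$, $Du\,x$ and the identity. Then \eqref{e:parts} with $X=\psi_rx$ gives the third identity, and \eqref{e:out} with $\chi=\omega_r$ the second. By \eqref{e:in} with $X=\omega_rx$,
\[
2\dot\bW+\dot\bH\approx-2(2\bW+\bH)+2(\bV+2\bG+\bH),
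\]
which gives the first.

Let $\alpha=0$. The field $z$ becomes tangent to $\Gamma$ after a smooth correction of order $|z|^2$. Its multiples $\omega_rz$ and $\psi_r|Y|^2z$, inserted in the first variation, give $\dot\Theta_r=\|z^\perp\|_r^2+O(r)$ and, for a fixed plane,
\[
r\frac d{dr}\|Y\|_r^2=-2\langle Y,z^\perp\rangle_r+O\Big(r+r^{-m-4}\int_{\B_r}|Y|^2|z^\perp|^2\,d\|T\|\Big).
\]
At a.e.\ $r$ the minimum over planes has the derivative given by the minimizing plane. The bounds involving $\bar\bH$ are trivial unless $\bar\bH$ is small. So we may assume $\liminf\bH=0$, in which case one tangent cone is flat and $\Theta(T,0)=Q+q/2$. For small $\bar\bH$ we apply Theorem~\ref{t:appr} over $\pi_r$, with $\ph=g(x')$ and $d^2=C\bar\bH$. This bounds the last error term. Since $\Theta_{0^+}=r^{-m}\int\omega_r\theta\,dx$, a Taylor expansion also gives, up to $O(\bar\bH^{1+\gamma})$,
\[
2(\Theta_r-\Theta_{0^+})\approx r^{-m}\int\omega_r|Du|^2-\|u\|_r^2,\qquad-\langle Y,z^\perp\rangle_r\approx\langle u,Du\,x-u\rangle_r .
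\]
The right sides agree by \eqref{e:out}. The terms $\sqrt r$ satisfy the three identities exactly.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:freq}]
Suppose first that \eqref{e:doub} holds on an interval of small radii, and let constants depend on $A$. If $\alpha>0$, Lemma~\ref{l:id} gives
\begin{equation}\label{e:mon1}
\dot\bI=2\bD+O(r^\gamma),\qquad\dot\bH/\bH=2\bG/\bH+o(1)=2\bI+o(1).
\end{equation}

Let $\alpha=0$. Since $\bV\geq\sqrt r/16$, we have $\dot\bW=(1+o(1))\bV$. So $\bW$ is positive and tends to $0$, $\bV\,dr/r$ is integrable, and $\bV(r)\leq C\bW(2r)\to0$. The second part of \eqref{e:mon1} still holds, because its errors are both $O(\bH^\gamma)$ and $o(1)/\bH$. Set $b:=\gamma/4$. We claim that
\begin{equation}\label{e:mon2}
r\frac d{dr}\Big(\max\{\bI,2\bW^b\}+\bW^b+C\sqrt r\Big)\geq b\,\bD\qquad\text{a.e.}
\end{equation}
Where $\bH>\bW^{1-b}$ the maximum is $2\bW^b$, whose derivative is at least $b\bW^{b-1}\bV\geq b\bV/\bH$. Where $\bH\leq\bW^{1-b}$ the maximum is $\bI$. There $\bH^{1+\gamma}=o(\bW)$, so $\bG=(2+o(1))\bW$ and
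\[
\dot\bI=2\bD+O(\bH^{\gamma-1}\bW)+O(\sqrt r).
\]
From $\bW^2\leq\bG^2\leq\bH\bV$ we get $\bH^{\gamma-1}\bW\leq\bH^\gamma\bV/\bW=o(1)\bW^{b-1}\bV$, which the derivative of $\bW^b$ absorbs. This proves \eqref{e:mon2}.

It remains to establish \eqref{e:doub}. The ratio $\bH/r^{2\alpha+1}$ is unbounded near $0$. So there are arbitrarily small $r_0$ at which it exceeds $1$ and is maximal over $[r_0,4r_0]$. There $\bI(r_0)\leq C_1$, with $C_1$ independent of $r_0$. Put $A:=2C_1+2\alpha+5$ and take $r_0$ small. If \eqref{e:doub} holds on $[r_1,r_0]$, then \eqref{e:mon1} and \eqref{e:mon2} give $\bI\leq C_1+1$ and $\dot\bH/\bH\leq A-1$ on this interval. So \eqref{e:doub} is strict at $r_1$, and by continuity it holds on $]0,r_0]$. Now $\bI$ is bounded, so it has a limit and $\bD\,dr/r$ is integrable. The limit is $\alpha$ because $\liminf\log\bH/\log r=2\alpha$. For $\alpha>0$ we also have $\bV\leq Cr^\alpha$.
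\end{proof}

\begin{proposition}[Blow-ups]\label{p:bu}
For a suitable choice of $\ph$ when $\alpha>0$, the following holds. If $r_j\to0$ and $\bH(r_j)\to0$, the approximations at scale $r_j$, divided by $\bH(r_j)^{1/2}$, subconverge in $L^2_{\rm loc}(\R^m)$ to a nonzero admissible Dir-minimizer $u$. It is homogeneous of degree $1+\alpha$, and $\sum_iu_i$ is even in $x_m$.
\end{proposition}

\begin{proof}
If $\alpha=0$, then $\dot\bH/\bH\to0$, so $\sqrt r=o(\bH)$. In both cases convergence and nontriviality follow from \eqref{e:doub} and Theorem~\ref{t:appr} at the scales $Lr_j$, with $L$ arbitrary. By \eqref{e:drop} and Theorem~\ref{t:freq}, $\|\nabla Y[z]-(1+\alpha)Y\|_{Lr_j}=o(\bH(r_j)^{1/2})$. Such a first order relation passes to the limit when we write it for the scalar functions $\sum_i\phi(u_i)$, with $\phi$ a test function. So $u$ is homogeneous.

The sum $\sum_iu_i$ is harmonic off $\Pi$ and has no jump. Its odd part is thus harmonic on $\R^m$, and vanishes unless $\alpha$ is an integer. If $\alpha=0$ it has the form $x_mv$, and $v=0$ because tilting $\pi_r$ cannot lower $\|Y\|_r$.

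Let $\alpha\geq1$ be an integer. For $h\in\cP_{1+\alpha}$ homogeneous of degree $1+\alpha$, and with the weights now evaluated at $x$, put $J_h(r):=r^{-m-2-2\alpha}\int\psi_r\,y\cdot h\,d\|S\|$. By direct computation and \eqref{e:lin},
\[
\dot J_h=r^{-m-2\alpha}\int y\cdot\Delta(\omega_rh)\,d\|S\|=O(r^{\gamma-\alpha}\bH^{1/2}).
\]
Since $\dot\bH/\bH\to2\alpha$, we get $J_h(r)=J_h(0)+O(r^{\gamma-\alpha}\bH^{1/2})$. Changing $\ph$ by $h'+O(|x|^{2+\alpha})$, with $h'$ like $h$, keeps the order maximal and changes $J_h(0)$ by $-\int\psi_1\theta\,h\cdot h'$. We choose $h'$ so that $J_h(0)=0$ for all $h$. Then the odd part vanishes.
\end{proof}

\section{Rectifiability}\label{s:rect}
We keep the notation of Section~\ref{s:freq}. Fix an integer $J\geq A+3$ and set $\cX:=\R Y+\cP_J$. When $\alpha=0$ we use coordinates adapted to $\pi_r$. Distances from $\cX$ are measured in $\|\cdot\|_r$.

\begin{lemma}\label{l:lower}
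There are $\eps,c>0$, depending on $p$, such that the following holds for small $r$.
\begin{itemize}
\item[(i)] If $\bH(r)\leq\eps$, then $|\langle Y,h\rangle_r|\leq\frac12\|Y\|_r\|h\|_r$ for all $h\in\cP_J$, and some unit $v\in T_p\Gamma$ satisfies $\dist(r\nabla Y[v],\cX)\geq c\,\bH^{1/2}$.
\item[(ii)] If $\bH(r)>\eps$, then $\alpha=0$ and some unit $v\in T_p\Gamma$ satisfies $\|rv^\perp\|_r\geq c$.
\end{itemize}
\end{lemma}

\begin{proof}
If (i) fails for all $\eps$ and $c$, take a blow-up $u$ as in Proposition~\ref{p:bu}. Since $\sum_iu_i$ is even, $u$ is orthogonal to $\cP_J$, so it is the second assertion that fails. The orthogonality keeps the coefficients in $\cX$ bounded. In the limit, each $v\in\Pi$ satisfies $\partial_vu_i=\lambda u_i+h$ for some $\lambda\in\R$ and $h\in\cP_J$, in the weak sense used above. Summing over $i$ and taking the odd part gives $h=0$. Then $\partial_v|u|^2=2\lambda|u|^2$, and homogeneity forces $\lambda=0$.

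So $u$ depends only on $x_m$, and its sheets are constant vectors times $|x_m|^{1+\alpha}$. Any upper sheet and any lower sheet form a function which can be varied freely among admissible maps, and which is therefore harmonic. As $Q\geq1$, all sheets are one linear function of $x_m$. This function is zero because $\sum_iu_i$ is even, a contradiction.

With $\eps$ fixed, if (ii) fails we obtain a tangent cone which is invariant along $T_p\Gamma$. It is flat, which contradicts $\bH>\eps$.
\end{proof}

\begin{lemma}\label{l:reif}
Let $E\subset\R^{m+n}$ be bounded. Suppose that for $p\in E$ and $j\geq j_0$ there are affine $k$-planes $V_{p,j}$ and numbers $\delta_j(p)\geq0$, with $\sum_j\delta_j(p)^2<\infty$, such that
\[
\dist(p',V_{p,j})\leq2^{-j}(\delta_j(p)+\delta_j(p'))\qquad\text{for all }p'\in E\cap\B_{2^{-j}}(p).
\]
Then $E$ is countably $k$-rectifiable.
\end{lemma}

\begin{proof}
Splitting $E$ and increasing $j_0$, we assume $\sum_j\delta_j^2\leq\eps^2$ on $E$, with $\eps$ small. If $k=0$, then $E$ is discrete. Let $k\geq1$. The hypothesis passes to limits of the sequences $(p,\delta_{j_0}(p),\delta_{j_0+1}(p),\dots)$. By a measurable selection we may thus assume that $E$ is compact and the $\delta_j$ are Borel.

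For a measure $\mu$ on $E$ let $\beta(p,t)^2:=\inf_Vt^{-k-2}\int_{\B_t(p)}\dist(\cdot,V)^2d\mu$, over affine $k$-planes. If $\mu(\B_t)\leq Dt^k$ for all balls of radius $t\leq4s$, Fubini's theorem gives, for small $s$,
\begin{equation}\label{e:beta}
\int_{\B_s}\int_0^s\beta(p,t)^2\,\frac{dt}t\,d\mu(p)\leq CD^2\eps^2s^k .
\end{equation}
By \cite[Theorems 3.3 and 3.4]{NV} there are dimensional $\delta_0,D_0$ with the following property. Let $\mu$ be either the restriction of $\cH^k$ to $E$, or $\rho^k$ times the counting measure of a $2\rho$-separated set. If the left side of \eqref{e:beta} is at most $\delta_0s^k$ for all $\B_s\subset\B_{2r}$, then $\mu(\B_r)\leq D_0r^k$, and in the first case $E\cap\B_r$ is countably $k$-rectifiable.

For the discrete measures only scales $t\geq\rho$ matter. The bound $D_0r^k$ at scale $r$ gives by covering a bound with $D=CD_0$ up to scale $16r$. For small $\eps$, \eqref{e:beta} then restores the constant $D_0$ at scale $2r$. By induction, and letting $\rho\to0$, we get $\cH^k(E\cap\B_r)\leq Cr^k$. Now \eqref{e:beta} applies to $\cH^k$ on $E$.
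\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:smooth}]
Split the two-sided points with $\alpha<\infty$ into countably many bounded sets $E$. On each we require that either $\alpha=0$ or $\alpha$ is bounded away from $0$. We also require that all constants and radii in Section~\ref{s:freq} and Lemma~\ref{l:lower}, and the $C^{J+1}$ norms of the references, are uniform. For $p\in E$ set
\[
\delta(p,r)^2:=\int_{4r}^{8r}(\bD_p+\bV_p+\rho^{2\gamma})\,\frac{d\rho}\rho .
\]
This is summable over dyadic $r$ by Theorem~\ref{t:freq}. Let $p=0\in E$ and $p'\in E\cap\B_r$. Primes denote objects at $p'$, taken at a radius $\rho\in[4r,8r]$ where $\bD'+\bV'\leq C\delta(p',r)^2$. We claim that, if $\bH=\bH_p(r)\leq\eps$, then
\begin{equation}\label{e:claim}
\dist(\nabla Y[z-p'],\cX)\leq C\delta(p',r)\bH^{1/2}.
\end{equation}

\emph{Case $\alpha=0$.} The plane of either point, tilted by $O(r)$, is a competitor at the other. So $\bH$ and $\bH'$ are comparable by \eqref{e:doub}, and the normal projections $P,P'$ differ by $C\bH^{1/2}$. Hence, for some $v\in\R^n$,
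\[
PY'=Y+x_mv+O(\bH^{1/2}|Y|+r^2),\qquad\nabla Y[z-p']=Y-P(z-p')^\perp+O(r^2).
\]
By \eqref{e:drop} we may replace $-(z-p')^\perp$ by $\lambda'Y'$. Since $|\lambda'|\bH^{1/2}\leq C\bV'^{1/2}$ and $\bH\geq\sqrt r$, all errors are as in \eqref{e:claim}.

\emph{Case $\alpha>0$.} The tangent planes at $p$ and $p'$ are $Cr^\gamma$-close. In the coordinates at $p$, the reference surface of $p'$ is thus the graph of $\ph+w$, with $w|_\Pi=0$. Moreover $Y'=M(Y-w)$ for a matrix function with $M$, $M^{-1}$, $DM$ bounded. On $B_{10}$ the map $\tilde w(x):=w(rx)/r$ is $Cr^J$-close in $C^2$ to its Taylor polynomial of degree $J$. Both references are formally minimal, so $|\Delta\tilde w|\leq Cr^\gamma\|\tilde w\|_{C^2}+Cr^J$. By finite dimensionality there is $h\in\cP_J$ whose rescaling is $C(r^\gamma\|w\|_r+r^J)$-close to $\tilde w$ in $C^1$.

Lemma~\ref{l:lower}(i) now gives $\|Y\|_r+\|w\|_r\leq C\|Y-w\|_r\leq C\bH'^{1/2}$. Exchanging $p$ and $p'$, we see that $\bH$ and $\bH'$ are comparable. By \eqref{e:drop}, up to errors allowed in \eqref{e:claim},
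\[
\nabla Y[z-p']\approx(1+\lambda')(Y-h)+Dh\,(x-x(p')).
\]
The right side lies in $\cX$ because $x(p')\in\Pi$. This proves \eqref{e:claim}.

Subtract \eqref{e:claim} for $p'$ from the same estimate for $p$. If $v=p'+O(r^2)$ is the projection of $p'$ on $T_p\Gamma$, we obtain
\[
\bH^{-1/2}\dist(\nabla Y[v],\cX)\leq C(\delta(p,r)+\delta(p',r)).
\]
If instead $\bH>\eps$, the same bound holds for $\|v^\perp\|_r$, since $p'^\perp=z^\perp-(z-p')^\perp$. In either case the square of the left side is a nonnegative quadratic form in $v\in T_p\Gamma$. By Lemma~\ref{l:lower} it is at least $c^2r^{-2}(v\cdot e)^2$ for a unit $e\in T_p\Gamma$ independent of $p'$. So $p'$ lies within $Cr(\delta(p,r)+\delta(p',r))$ of the $(m-2)$-plane $T_p\Gamma\cap e^\perp$, and Lemma~\ref{l:reif} applies.
\end{proof}

\section{Exponential contact}\label{s:gevrey}
From now on $\Gamma$ is of Gevrey class $2$ and $0$ is a point of infinite order. We fix coordinates adapted to the tangent plane $\pi$, and restrict $T$ to a neighborhood of $0$ in which $|z''|\leq|x|/10$ on $\supp(T)$.

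\begin{proposition}\label{p:exp}
There are $c,C>0$ such that for every small $r$ there is a minimal graph over the disk $B_r\subset\pi$, with slope at most $Cr$ and second derivatives at most $C$, whose $e^{-c/r}$-neighborhood contains the part of $\supp(T)$ over that disk.
\end{proposition}

For a reference $\ph$ put $\bd(r)^2:=r^{-m-2}\int_{|x|<r}|y|^2\,d\|S\|$. Set $\iota:=\frac1{100}$. The first ingredient is a decay estimate whose constant is close to $1$, uniformly in the degree.

\begin{lemma}\label{l:decay}
There are geometric $\eps,C_0>0$ with the following property. Let $k\geq2$, $K\leq\eps k^{-C_0}$, $D\ph(0)=0$ and $\bd(r)=O(r^{k+1})$. Suppose that $R(|D^2\zeta|+|D^2\ph|)\leq\eps/k$ on $B_R$, and that for all $r\leq R$
\[
\bd(r)\leq K,\qquad\Big(r^{2-m}\int_{B_r}|F|^2dx\Big)^{1/2}+k^{-m}r\sup_{B_r}|F|\leq\eps kK\Big(\frac rR\Big)^{k+1}.
\]
Then $\bd(r)\leq1.01\,K(r/R)^{k+1-\iota}$ for $r\leq R$.
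\end{lemma}

\begin{proof}
We may assume a priori that $\bd(r)\leq2K(r/R)^{k+1-\iota}$. Indeed, the hypotheses persist when $R$ is decreased, this bound holds for very small $R$, and the conclusion for $R$ implies it for radii up to $(1+\frac1{10k})R$.

Rescale so that $R=1$. Set $\lambda:=k+2-\iota$, $c:=m+2\lambda-2$ and $\sigma:=\vartheta/k$, with $\vartheta$ small. Let $\chi$ be a cut-off equal to $1$ on $[0,e^{-\sigma}]$ and to $0$ on $[1,\infty[$. For $r\leq e^{-2\sigma}$ define
\begin{gather*}
\chi_r:=r^{-m-2\lambda}\chi(|x|/r),\qquad[\,\cdot\,]:=\int\chi_r\,\cdot\;d\|S\|,\\
h:=[|u|^2],\qquad w:=Du\,x-\lambda u,\qquad N:=(aDu)\,x,\qquad\ell:=\tfrac12|x|^2a[Du,Du].
\end{gather*}
We have $\nabla(|x|^2\chi_r)=-(c\chi_r+\dot\chi_r)x$. We use \eqref{e:parts} with $X=\chi_rx$, \eqref{e:out} with $|x|^2\chi_r$, and \eqref{e:in} with $X=|x|^2\chi_rx$ minus $\lambda$ times the preceding identity. Writing $\partial=r\frac d{dr}$ and $\eta=\eps r/k$, we get
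\begin{align}
\partial h&=2[u\cdot w],\label{e:m1}\\
(\partial+c)[N\cdot u]&=2[\ell]+[|x|^2F\cdot u],\label{e:m2}\\
\partial[\ell-N\cdot w]&=c[N\cdot w]-[|x|^2F\cdot w]+O(\eta[\ell]).\label{e:m3}
\end{align}
Let $\mathcal E$ denote a quantity $C_\vartheta\eps K^2r^{\min\{\iota,\gamma\}}$. The errors omitted above are at most $C_\vartheta k^CK^{2+\gamma}r^\gamma$, hence at most $\mathcal E$ if $C_0$ is large in terms of $\eps$. The hypotheses, and \eqref{e:out} with the square of a slightly wider cut-off, give
\[
h\leq4K^2,\qquad[\ell]\leq C_\vartheta k^2K^2,\qquad[|x|^4|F|^2]\leq C\eps^2k^2K^2r^{2\iota}.
\]
Also $N-\lambda u=w+O(\eta\sqrt\ell)$. All the bracketed quantities tend to $0$ as $r\to0$.

Put $W:=[\ell-N\cdot w]-c\lambda h/2$. By \eqref{e:m1}, \eqref{e:m3} and Young's inequality,
\[
\partial W\geq-C(k\eta^2+\eta)[\ell]-Ck^{-1}[|x|^4|F|^2]-\mathcal E\geq-k\mathcal E,
\]
so $W\geq-k\mathcal E$. Then \eqref{e:m1} and \eqref{e:m2} give
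\[
(\partial+c)[(N-\lambda u)\cdot u]\geq2W+2[(N-\lambda u)\cdot w]+[|x|^2F\cdot u]-\mathcal E\geq-k\mathcal E .
\]
Since $c\geq k$, integration from $0$ yields $[(N-\lambda u)\cdot u]\geq-\mathcal E$. Hence $\partial h\geq-\mathcal E$, and $h(r)\leq h(e^{-2\sigma})+C_\vartheta\eps K^2$. As $r^{m+2}\bd^2$ is nondecreasing, we conclude that $\bd(r)\leq e^{C\vartheta}(1+C_\vartheta\eps)Kr^{k+1-\iota}$ for all $r\leq1$. Choose $\vartheta$, then $\eps$, then $C_0$.
\end{proof}

Let $\sum_{i\geq1}p_i$ be the Taylor series of the reference which describes the manifold $M$ of infinite order contact, with $p_i$ homogeneous of degree $i+1$. Set
\[
\ph_k(x):=g(x')+\sum_{i=1}^k\big(p_i(x)-p_i(x',0)\big),
\]
and let $\bd_k$ and $F_k$ correspond to $\ph_k$. Then $\bd_k=O(r^{k+1})$ and $F_k=O(|x|^k)$. Fix a small $E_0>0$, then $\delta>0$ very small in terms of $E_0$ and $T$. Put
\[
r_k:=\delta/k,\qquad E_k:=(0.9)^kE_0,\qquad|p|_r^2:=r^{-m-2}\int_{B_r}\theta|p|^2dx .
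\]
Note that $k^CE_k$ is uniformly small for each fixed $C$.

\begin{lemma}\label{l:tail}
If $|p_i|_{r_i}\leq1.1\,E_i$ for $i\leq k$, then $r_k(|D^2\zeta|+|D^2\ph_k|)\leq CE_0/k$ on $B_{r_k}$, and for $r\leq r_k$
\[
\Big(r^{2-m}\int_{B_r}|F_k|^2\Big)^{1/2}+k^{-m}r\sup_{B_r}|F_k|\leq CE_0\,kE_k\,(r/r_k)^{k+1}.
\]
Here $C$ is dimensional, and $\delta$ may be replaced by any smaller number.
\end{lemma}

\begin{proof}
Rescale so that $r_k=1$, and write $(D\zeta,D\ph_k)=\sum_{i=1}^kU_i+U_*$ with $U_i$ homogeneous of degree $i$. By the Gevrey bounds the Taylor remainder satisfies $|U_*|+|x||DU_*|\leq(C_\Gamma\delta|x|)^{k+1}$, and the $\zeta$-component of $U_i$ is at most $(C_\Gamma\delta i/k)^i$. For a homogeneous polynomial of degree $i$ on $B_1$, differentiation costs a factor $Ci$ in $L^2$, and passing from $L^2$ to $L^\infty$ costs $Ci^m$. Hence
\begin{equation}\label{e:Ui}
\|U_i\|_{L^2(B_1)}\leq CiE_i(i/k)^i ,
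\end{equation}
which gives the first assertion.

We have $-F_k=\dv(D\ph_k+\cN(D\zeta,D\ph_k))$, with $\cN$ analytic and vanishing to second order. Since $F_k=O(|x|^k)$, only the terms of order greater than $k$ under the divergence contribute. Those involving $U_*$ are bounded by $E_0E_k$ for small $\delta$. Let $U'$ be the sum of the $U_i$ with $i\leq3k/4$ and $U''$ the sum of the others. Then
\[
\cN(U'+U'')=\cN(U')+D\cN(U')U''+O(|U''|^2).
\]
The last term has order greater than $k$, and contributes at most $Ck^CE_0^2(0.9)^{3k/2}\leq CE_0E_k$. By \eqref{e:Ui}, $|U'|+|DU'|\leq CE_0/k$ at the points $\tau x$ with $|x|=1$, $\tau\in\mathbb C$, $|\tau|\leq\frac43$. By Cauchy's estimates, the terms of degree $j$ of $\cN(U')$ and of $D\cN(U')$ have $C^1$ norm at most $C(E_0/k)^2(\frac34)^j$ and $C(E_0/k)(\frac34)^j$ respectively. So the first term contributes at most $CE_0E_k$. The second contributes, in $L^2$, at most
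\[
C\sum_{3k/4<i\leq k}\ \sum_{j>k-i}\frac{E_0}k\Big(\frac34\Big)^jk^2E_i\Big(\frac ik\Big)^i\leq CE_0\,kE_k\sum_{3k/4<i\leq k}\Big(\frac ik\Big)^i\leq CE_0\,kE_k ,
\]
and in $L^\infty$ at most $Ck^m$ times as much. On $B_r$ every term gains the factor $r^{k+1}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:exp}]
We show by induction that
\begin{equation}\label{e:ind}
|p_k|_{r_k}\leq1.1\,E_k,\qquad\bd_k(r)\leq2.3\,E_k(r/r_k)^{k+1-\iota}\quad\text{for }r\leq r_k .
\end{equation}
For $k=1$ this holds when $\delta$ is small. Assume it up to $k-1$. Since $(\frac k{k-1})^{k-\iota}\geq e$ and $2.3<0.9\,e$,
\begin{equation}\label{e:prev}
\bd_{k-1}(r)\leq E_k(r/r_k)^{k-\iota}\qquad\text{for }r\leq r_{k-1}.
\end{equation}
Let $s\in\,]0,1]$ be maximal with $|p_k|_{sr_k}\leq1.1\,E_k$. Set $\rho:=s^{k/\iota}r_k$ and $E:=E_k(\rho/r_k)^{k-\iota}=E_k(\rho/sr_k)^k$. Then $|p_k|_\rho\leq1.1\,E$, with equality if $s<1$.

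The displacements of $\ph_{k-1}$ and $\ph_k$ differ by $p_k-p_k(x',0)$. By the Gevrey bound, the last term has norm at most $10^{-3}E(r/\rho)^k$ at scales $r\leq\rho$. The two measures $\|S\|$ differ by a factor $1+O(E_0)$. By \eqref{e:prev} and Theorem~\ref{t:appr}(i), the excess relative to $\ph_{k-1}$ satisfies $\mu(B_r)\leq Ck^CE_k^2r^m$ for $r\leq r_k$, so it is negligible in integrals of $|p_k|^2$. Thus $\bd_{k-1}(r)$, $\bd_k(r)$ and $|p_k|_r$ satisfy the triangle inequalities up to a factor $1.01$ and an error $10^{-3}E(r/\rho)^k$.

In particular $\bd_k\leq2.2\,E$ on $]0,\rho]$. By Lemma~\ref{l:tail}, with $s\delta$ in place of $\delta$, we can apply Lemma~\ref{l:decay} with $R=\rho$ and $K=2.2\,E$. It gives $\bd_k(r)\leq2.3\,E(r/\rho)^{k+1-\iota}$ for $r\leq\rho$. The triangle inequality at $r=\rho/100$ then yields
\[
|p_k|_\rho\leq\big(1.01\cdot100^\iota\,(1+0.023)+10^{-3}\big)E<1.1\,E .
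\]
So $s=1$, and \eqref{e:ind} follows.

Given $r$, take the largest $k$ with $r_k\geq4r$. Then $\bd_k(r_k)$ and $F_k$ are bounded by $e^{-c/r}$. By the lower density bound, so is $|Y_{\ph_k}|$ on the support over $B_{2r}$, with a smaller $c$. The $C^4$ norm of $\ph_k$ is at most polynomial in $k$, so by interpolation $F_k$ is exponentially small in $C^1$. The contraction principle in $C^{2,1/2}$ gives a minimal graph exponentially close in $C^2$ to $\{Y_{\ph_k}=0\}$.
\end{proof}

\section{Carleman estimate and collapse of the sheets}\label{s:carl}
We now work away from $\Gamma$, in the interior case of Assumption~\ref{i:cyl}, and write $x=(z',z_m)$. The projection of $\Gamma$ divides a small disk of $\pi$ into $\Omega^+$ and $\Omega^-$. The spread of the sheets is measured by
\[
\nu(E):=\min_w\int_{\{x\in E\}}|z''-w(x)|^2\,d\|T\|,
\]
where $w$ ranges over Borel maps. The conditional mean of $z''$ is a minimizer for every $E$, so $\nu$ is a measure.

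\begin{proposition}\label{p:collapse}
Each of $\Omega^\pm$ contains a nonempty open set on which $\nu$ vanishes.
\end{proposition}

Let us first see how this completes the argument.

\begin{proof}[Proof of Theorem~\ref{t:uc}]
By Almgren's theorem the interior singular set is $\cH^{m-1}$-null. Over the disk we can therefore write $T=\sum_jQ_j\a{M_j}$, with additive masses, where the $M_j$ are the components of the interior regular set. Each $\partial\a{M_j}$ is a multiple of $\a\Gamma$ (see the proof of \cite[Theorem 2.1]{DDHM}). The multiple is the difference of the degrees of $M_j$ over $\Omega^+$ and $\Omega^-$.

Where $\nu$ vanishes, a.e.\ slice of $T$ is supported in one point. So exactly one component $M^+$ has nonzero degree over $\Omega^+$. That degree is $1$ and the multiplicity of $M^+$ is $Q+q$. Over $\Omega^-$ we find in the same way $M^-$, of multiplicity $Q$, hence different from $M^+$. Thus $\partial\a{M^\pm}=\pm\a\Gamma$, and the other components add up to a minimizing cycle $T'$.

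By projection, $M^\pm$ have density at least $\frac12$ at $0$. Since $\Theta(T,0)=Q+q/2$, both densities equal $\frac12$ and $0\notin\supp(T')$. The minimizing cycle $\a{M^+}+\a{M^-}$ has density $1$ at $0$, so it is a smooth submanifold there.
\end{proof}

\subsection{Fitting a minimal graph}
In the next two lemmas $\gamma$ may denote a smaller geometric exponent.

\begin{lemma}\label{l:fit}
In the interior case of Assumption~\ref{i:cyl}, let $F_\ph=0$ and $\nu(B_1)\leq\sigma^2$, with $\eta$, $d$ and $\sigma>0$ small. Then there is a minimal graph $\ph'$ over $B_{1/2}$ with $\|\ph'-\ph\|_{C^2}\leq(d+\sigma)^{1/2}$ and
\[
\int_{\{x\in E\}}|Y_{\ph'}|^2\,d\|T\|\leq C\nu(E)+\sigma^{2+\gamma}\qquad\text{for all Borel }E\subset B_{1/2}.
\]
\end{lemma}

\begin{proof}
Suppose that the height over $B_R$, $R\in[\frac12,1]$, is at most $d$. Let $s:=d^b$, with $b$ small. Cover $B_{R-s}$ by balls of radius comparable to $s$, and patch the averages of the maps of Theorem~\ref{t:appr}(ii) by a partition of unity. The resulting function $\bar f$ has $W^{1,2}$ norm at most $s^{-C}d$. It is the mean of the sheets of $S$, except over a set which carries mass $s^{-C}d^{2+\gamma}$. By \eqref{e:lin}, $|\int a[D\bar f,DZ]|\leq s^{-C}d^2\Lip(Z)$ for all $Z$ on $B_{R-s}$ vanishing on the boundary.

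Let $w$ solve $\dv(aDw)=0$ in $B_{R-s}$ with the boundary values of $\bar f$. Testing with solutions of the same system with bounded right side gives $\|\bar f-w\|_{L^1}\leq s^{-C}d^2$. By Nash's inequality, $\|\bar f-w\|_{L^2}\leq s^{-C}d^{1+2/(m+2)}$. On $B_{R-2s}$ we have $\|w\|_{C^{2,1/2}}\leq s^{-C}d$, so the contraction principle gives there a minimal graph $\ph_1=\ph+w+O(s^{-C}d^2)$ in $C^2$. For $b$ small and a geometric $\gamma_1>0$,
\[
\int_{\{x\in E\}}|Y_{\ph_1}|^2\,d\|T\|\leq C\nu(E)+d^{2+2\gamma_1}\qquad\text{for }E\subset B_{R-2s}.
\]
If $d^{2+2\gamma_1}\leq\sigma^{2+\gamma_1}$ we stop. Otherwise the new height is at most $d^{1+c}$ and we repeat. The process terminates. The total loss of radius is $O(d^b)$ and the total change in $C^2$ is $O(d^{1-Cb})$.
\end{proof}

\subsection{The Carleman estimate}
Call $\Phi$ \emph{$\Lambda$-convex} if $\nabla\Phi\neq0$ and $D^2\Phi$ has trace at least $\Lambda$ on every $2$-plane containing $\nabla\Phi$. Under a conformal change of metric these traces are only multiplied by the conformal factor.

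\begin{lemma}\label{l:carl}
In the interior case of Assumption~\ref{i:cyl}, with $B_1$ centered at $0$, let $F=0$, $D\ph(0)=0$ and $|D^2\ph|\leq1/\kappa$, where $\kappa$ is large and $d$ is small. Let $\Phi$ be $\Lambda$-convex on $B_1$, with $\Phi(0)=0$, $0<\Lambda\leq\kappa\leq|\nabla\Phi|$ and $\|\Phi\|_{C^3}\leq C_*\kappa$. Then, with $C$ depending on $C_*$,
\[
\Lambda\int_{|x|<c_0/4}e^{2\Phi}|y|^2\,d\|S\|\leq C\int_{|x|<1}e^{2\Phi}|y|^2\,d\|S\|+e^{C\kappa}d^{2+\gamma}.
\]
\end{lemma}

\begin{proof}
We work with the map $f$ of Theorem~\ref{t:appr} and omit errors $e^{C\kappa}d^{2+\gamma}$. Put $v:=e^\Phi f$ and $V:=|\nabla\Phi|^2-\Delta\Phi$. Up to a boundary term, $\int|Df|^2=\int e^{-2\Phi}(|Dv|^2-V|v|^2)$. The variation $e^{2\Phi}(Dv\,X+\beta v)$ of $v$ is the sum of an inner and an outer variation of $f$. Along it the Dirichlet energy has first variation twice
\begin{multline}\label{e:carl}
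\int Dv:(Dv\,DX)+2(Dv\,X)\cdot(Dv\,\nabla\Phi)+(\beta-\tfrac12\dv X)(|Dv|^2-V|v|^2)\\
+\tfrac12(X\cdot\nabla V)|v|^2+v\cdot Dv\,(\nabla\beta+2\beta\nabla\Phi).
\end{multline}
The area integrand is even in the slope, so $a$ is $C\kappa^{-2}$-close to the identity in $C^1$. By \eqref{e:out} and \eqref{e:in}, \eqref{e:carl} vanishes up to the error caused by this difference.

First take $X=0$ and $\beta=\chi^2$, with $\chi$ a cut-off in $B_{c_0}$. Integrating the last term by parts,
\begin{equation}\label{e:cacc}
(1+O(\kappa^{-2}))\int\chi^2|Dv|^2=\int\chi^2|\nabla\Phi|^2|v|^2+O(\kappa)\int|v|^2 .
\end{equation}
In particular $\int_{B_{c_0/2}}|Dv|^2\leq C\kappa^2\int|v|^2$.

Now let $\chi$ be supported in $B_{c_0/2}$ and equal to $1$ on $B_{c_0/4}$. Set $e:=\nabla\Phi/|\nabla\Phi|$, $h:=D^2\Phi[e,e]$, $X:=\chi^2\nabla\Phi$ and $\beta:=\frac12\dv X+\chi^2h$. The error caused by $a$ is at most $C\kappa^2\int|v|^2$. We have $\frac12X\cdot\nabla V-\chi^2hV=O(\kappa^2)$, $|\beta|\leq C\kappa\chi$ and $|\nabla\beta|\leq C\kappa$. By Young's inequality, \eqref{e:carl} gives
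\[
\int\chi^2\big(D^2\Phi[Dv,Dv]+h|Dv|^2+|Dv\,\nabla\Phi|^2\big)\leq C\kappa^2\int|v|^2 .
\]
For $\xi=\xi_1e+\xi_2$ with $\xi_2\perp e$, the quadratic form on the left is at least
$\Lambda|\xi_2|^2-C\kappa|\xi_1||\xi|+\kappa^2\xi_1^2\geq(\Lambda-C)|\xi|^2$.
So $\Lambda\int\chi^2|Dv|^2\leq C\kappa^2\int|v|^2$, and \eqref{e:cacc} finishes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{p:collapse}}
We treat $\Omega^+$, the other side being symmetric. Use the inversion $X=x/|x|^2$, set $R:=|X|$ and $t:=X_m$, and regard $\nu$ as a measure in $X$. Balls in these variables are written $B(X,\rho)$. For large $t_0$ the half-space $\{t>t_0/4\}$ corresponds to a ball in $\Omega^+$. Proposition~\ref{p:exp} gives
\begin{equation}\label{e:apriori}
\nu(B(X,t/10))\leq e^{-cR}\qquad\text{for }t\geq t_0/2 .
\end{equation}
For $j\geq0$ put $\tau_j:=2^j$, $t_j:=t_0(2-\tau_j^{-1/4})$, $L:=\tau_j-\log R$, $b(t):=t-\sqrt t$, and
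\begin{gather*}
\Phi_j:=\eps\big(AR+L\,(b(t)-b(t_j))\big),\qquad\cU_j:=\{t\geq t_j,\ L\geq L_0\},\\
\ell(X):=K^{1/2}\big(R^{-1}+Lt^{-3/2}\big)^{-1/2}.
\end{gather*}
The constants are chosen in this order: $A$ and $L_0$ large and dimensional, $\eps$ small, $K$ large, $t_0$ large. On $\cU_j$ we have $\tau_j^{-1/2}\leq\ell\leq K^{1/2}L^{-1/2}t^{3/4}\ll t$. We prove by induction that
\begin{equation}\label{e:goal}
m_j(X):=\int_{B(X,\ell(X))}e^{2\Phi_j}\,d\nu\leq1\qquad\text{for all }X\in\cU_j .
\end{equation}
On a compact subset of $\{t>2t_0\}$ we have $\Phi_j\geq c\tau_j$ for large $j$, and $C\tau_j^{m/2}$ of these balls cover it. So \eqref{e:goal} implies that $\nu=0$ on $\{t>2t_0\}$.

The set $\cU_0$ is empty. Assume \eqref{e:goal} for the indices below $j$. Since $\cU_j$ is bounded, $M:=\sup m_j$ is finite. Suppose $M>1$, and pick $X\in\cU_j$ with $m_j(X)\geq M/2$. Let $B:=B(X,C_2\ell(X))$, with $C_2$ a large geometric constant.

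\emph{Step 1.} On $B\setminus\cU_j$ we have $\Phi_j\leq\eps(A+L_0)R$. For small $\eps$ the integral of $e^{2\Phi_j}$ over this set is at most $1$, by \eqref{e:apriori}. The function $\ell$ varies by a bounded factor on $B$, so a geometric number of the balls in \eqref{e:goal} covers $B\cap\cU_j$. Hence
\begin{equation}\label{e:max}
\int_Be^{2\Phi_j}\,d\nu\leq CM .
\end{equation}

\emph{Step 2.} Let $i<j$ and $\rho\leq ct\tau_i^{-1/4}$. If $\log R\leq\tau_i/4$, then $B(X,\rho)\subset\cU_i$ and $\Phi_i\geq c\eps\tau_i^{3/4}t$ on it. Covering it by at most $(Ct\tau_i)^m$ balls, we get from the induction hypothesis
\begin{equation}\label{e:small}
\nu(B(X,\rho))\leq\exp(-c\eps\tau_i^{3/4}t).
\end{equation}
If $\log R>\tau_i/4$, then \eqref{e:apriori} gives the bound $e^{-c\tau_i}$. Choosing $\tau_i$ comparable to $1/\rho$ when $\rho<1$, we find, with $c$ depending on $\eps$,
\begin{equation}\label{e:allscales}
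\nu(B(X,\rho))\leq\exp(-cR-c\rho^{-3/4})\qquad\text{for }\ell\leq\rho\leq t/10 .
\end{equation}

The ball $B$ has diameter comparable to $\ell/R^2$ in the variable $x$. Let $\sigma^2:=(\ell/R^2)^{-m-2}\nu(B)$, which is positive because $m_j(X)>0$. We claim that
\begin{equation}\label{e:sigma}
L\ell=o(\log(1/\sigma))\qquad\text{as $t_0\to\infty$, uniformly in $j$ and $X$.}
\end{equation}
Indeed $L\ell\leq K^{1/2}\tau_j^{1/2}t^{3/4}$. If $\log R\leq\tau_j/8$, use \eqref{e:small} with $i=j-1$. Otherwise $L\ell\leq C K^{1/2}R^{3/4}\log R$, and we use \eqref{e:allscales}.

\emph{Step 3.} Start from the graph of Proposition~\ref{p:exp} and apply Lemma~\ref{l:fit} on concentric dyadic balls, from the size of $B(X,t/10)$ down to a ball inside $B$ of comparable size. By \eqref{e:allscales} the corrections to the first and second derivatives, in the original units, add up to at most $e^{-cR}$. We obtain a minimal graph $\ph$ with $|D\ph|\leq C/R$ and $|D^2\ph|\leq C$. Over a fixed fraction of $B$ it satisfies the conclusion of Lemma~\ref{l:fit}, with $C\sigma$ in place of $\sigma$.

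\emph{Step 4.} On $B$, with $\omega:=X/R$, we compute
\[
\eps^{-1}\nabla\Phi_j=Lb'e_m+O(A),\qquad\eps^{-1}D^2\Phi_j=\frac AR({\rm Id}-\omega\otimes\omega)+\frac L{4t^{3/2}}e_m\otimes e_m+O\Big(\frac1R\Big).
\]
The last constant is dimensional, and ${\rm Id}-\omega\otimes\omega$ has trace at least $1$ on every $2$-plane. For $A$ and then $L_0$ large, $\Phi_j$ is therefore $c\eps K\ell^{-2}$-convex on $B$. Return to the variable $x$, and rescale by a geometric multiple of $\ell/R^2$ so that $B_{c_0/8}$ contains $B(X,\ell)$. We fix $C_2$ so that $\ph$ is defined on $B_2$. By conformal invariance, $\Phi_j-\Phi_j(X)$ satisfies the hypotheses of Lemma~\ref{l:carl}, with $\kappa$ comparable to $\eps L\ell$, $\Lambda=c\eps K$, and $c$, $C_*$ geometric. In these units $|D^2\ph|\leq C\ell/R^2\ll1/\kappa$, because $L\ell^2\leq Kt^{3/2}\ll R^2$.

Rotate the coordinates so that the tangent plane of $\ph$ at the center becomes horizontal, and compose the weight with the projection of that plane onto $\pi$. This projection is an isometry up to $O(R^{-2})$, so $\Lambda$ changes by $O(L\ell^2R^{-2})=o(1)$. The old and new displacements are both comparable to the distance from the graph of $\ph$. The support of $T$ lies within $C(\kappa^{-1}+\sigma^\gamma)\leq C/\kappa$ of the new plane, so on it the old and new weights differ by a bounded amount.

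By \eqref{e:sigma} we have $e^{C\kappa}\sigma^\gamma\leq1$. Therefore the error terms in Lemmas~\ref{l:fit} and~\ref{l:carl} are bounded by a geometric multiple of $\int_Be^{2\Phi_j}d\nu$. The two lemmas and \eqref{e:max} give
\[
c\eps K\,\frac M2\leq c\eps K\,m_j(X)\leq C\int_Be^{2\Phi_j}\,d\nu\leq CM ,
\]
with $c$ and $C$ geometric. This is impossible for $K$ large, which proves \eqref{e:goal}. \qed

\appendix
\section{Sharpness of the Gevrey exponent}
We prove Theorem~\ref{t:main}(b). The construction is a quantitative version of the one behind the example in \cite{DDHM}, and rests on classical boundary zero sets of holomorphic functions, cf.\ \cite{Car}.

Let $a:=1/(s-1)<1$ and $0<D<1-a$. Take a self-similar Cantor set $E\subset[0,1]$ of dimension $D$, with its natural measure $\lambda$. For ${\rm Im}\,z\geq0$, $z\notin E$, put
\[
G(z):=\int\big(-i(z-w)\big)^{-a-D}\,d\lambda(w),\qquad f:=e^{-G}.
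\]
Let $|z|\leq3$ and $\rho:=\dist(z,E)$. Since $a+D<1$, the function $G$ extends holomorphically to the disk of radius $c\rho$ about $z$, and there
\[
{\rm Re}\,G\geq c\int|z-w|^{-a-D}\,d\lambda(w)\geq c\rho^{-a}.
\]
Cauchy's estimates give
\[
|f^{(k)}(z)|\leq k!\,(c\rho)^{-k}e^{-c\rho^{-a}}\leq C^{k+1}(k!)^{1+1/a}=C^{k+1}(k!)^s .
\]
So $f$, extended by zero on $E$, is of Gevrey class $s$ up to the real axis and vanishes exactly on $E$.

In the ball of radius $2$ of $\mathbb C^2$, let $T$ be the sum of $\a{\mathbb C\times\{0\}}$ and the graph of $f$ over the upper half-plane. The K\"ahler form calibrates $T$, and $\partial T$ is the graph of $f$ over $\R$. Near a point of $E\times\{0\}$ the support contains a piece of $\mathbb C\times\{0\}$ but is not contained in it. These points are therefore two-sided and singular. The product with $\R^{m-2}$, placed in $\R^{m+n}$, is again calibrated. Its boundary singular set has dimension at least $m-2+D$. \qed

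\end{document}
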